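\documentclass{amsart}
\usepackage{geometry}
\usepackage{amssymb,amsmath}

\newtheorem{prop}{Proposition}[section]
\newtheorem{lemma}[prop]{Lemma}
\newtheorem{cor}[prop]{Corollary}
\newtheorem{theorem}[prop]{Theorem}
\newtheorem{hypoth}[prop]{Hypotheses}

\newcommand{\RR}{\mathbb{R}}
\newcommand{\HH}{\mathbb{H}}
\newcommand{\FF}{\mathbb{F}}
\newcommand{\TT}{\mathbb{T}}
\newcommand{\cQ}{\mathcal{Q}}
\newcommand{\cD}{\mathcal{D}}
\newcommand{\cL}{\mathcal{L}}
\newcommand{\cH}{\mathcal{H}}

\title{The Fefferman--Stein inequality for the Kakeya maximal operator}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}

\begin{abstract}
Let $K_\delta$ be the maximal operator over tubes of eccentricity $\delta$ in $\RR^n$, and let $w$ be an arbitrary weight. For $n=3$, we show that $K_\delta$ maps $L^p(K_\delta w)$ to $L^p(w)$ with norm $O(\delta^{1-3/p-\epsilon})$ in the whole range $1<p\le 3$. In $\RR^n$ we prove the corresponding bound, with a logarithmic loss, for $p\le n-2+\frac4{n+1}$. It was known for $p\le \frac{n+2}2$. The proofs combine the geometry of convex sets with an unweighted estimate, which we obtain from the quaternionic Monge--Amp\`ere equation.
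\end{abstract}

\maketitle

In \cite{FS}, Fefferman and Stein proved that the Hardy--Littlewood maximal operator $M$ controls its own weighted theory. For every weight $w$, meaning a non-negative locally integrable function, and every $p>1$,
\begin{equation}\label{fs}
\lambda\, w(\{Mf>\lambda\})\le C\int |f|\, Mw, \qquad \int (Mf)^p\, w\le C_p\int |f|^p\, Mw .
\end{equation}
This paper is about the same question for the Kakeya maximal operator.

A tube of length $\ell$ and radius $r$ is the open $r$-neighborhood of a segment of length $\ell$. Its eccentricity is $r/\ell$. For $0<\delta\le 1/2$, let $K_\delta f(x)$ be the supremum of the averages of $|f|$ over all tubes of eccentricity $\delta$ that contain $x$. The tubes may have any length and any direction. Throughout the paper, $n\ge2$ and $L=1+\log_2(1/\delta)$. The problem is to prove that
\begin{equation}\label{main}
\|K_\delta f\|_{L^p(w)}\le C\,\delta^{1-n/p}\,\|f\|_{L^p(K_\delta w)}\qquad\text{for } 1<p\le n,
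\end{equation}
for all weights $w$ on $\RR^n$, with a constant $C$ that grows more slowly than any power of $1/\delta$. The case $w=1$ is a form of the Kakeya maximal conjecture.

We solve this problem in $\RR^3$. In every dimension, we prove \eqref{main} in a range of $p$ that comes within $2$ of the endpoint.

\subsection{Earlier work}

M\"uller and Soria \cite{MS} proved \eqref{main} in the plane. Vargas \cite{V} proved it for $p\le (n+1)/2$. Tanaka enlarged the range in \cite{T1}, and in \cite{T2} he reached the exponent of Wolff's unweighted theorem \cite{W}.

\begin{theorem}[\cite{T2}]\label{tanaka}
For $1<p\le (n+2)/2$, inequality \eqref{main} holds with $C$ bounded by a constant times a power of $L$.
\end{theorem}

As far as we know, this is the largest range in the literature, although the unweighted theory has moved a long way since. Wang and Zahl \cite{WZ} proved the Kakeya set conjecture in $\RR^3$, and the preprint \cite{O} proves the unweighted maximal conjecture in $\RR^3$. We will use the theorem of Wang and Zahl in the following form, which is Theorem 1.1 of \cite{GWZ} with the full shading. A $\delta$-tube is a tube of length 1 and radius $\delta$.

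\begin{theorem}[\cite{WZ}, \cite{GWZ}]\label{wz}
For each $\beta>0$ there is an $\eta>0$ so that the following holds for all sufficiently small $\delta$. Let $\TT$ be a finite set of $\delta$-tubes in $\RR^3$. Suppose that $\sum_{T\in\TT,\,T\subset W}|T|\le\delta^{-\eta}|W|$ for every convex set $W$. Then
$$\Big|\bigcup_{T\in\TT}T\Big|\ge\delta^\beta\sum_{T\in\TT}|T|.$$
\end{theorem}

\subsection{Statement of results}

Our first theorem gives the full range in three dimensions.

\begin{theorem}\label{three}
Let $1<p\le3$ and $\epsilon>0$. For every weight $w$ on $\RR^3$,
$$\|K_\delta f\|_{L^p(w)}\le C_{p,\epsilon}\,\delta^{1-3/p-\epsilon}\,\|f\|_{L^p(K_\delta w)}.$$
\end{theorem}

The second theorem holds in all dimensions. Define
$$p_n=\frac{n^2-n+2}{n+1}=n-2+\frac4{n+1}.$$

\begin{theorem}\label{high}
Let $1<p\le p_n$. For every weight $w$ on $\RR^n$,
$$\|K_\delta f\|_{L^p(w)}\le C_{n,p}\,L^{C_n}\,\delta^{1-n/p}\,\|f\|_{L^p(K_\delta w)}.$$
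\end{theorem}

This improves Theorem \ref{tanaka} for every $n\ge5$. We do not reach $p=n$ when $n\ge4$, and we get no new exponents when $n=4$. We also do not know whether the factor $\delta^{-\epsilon}$ in Theorem \ref{three} can be replaced by a power of $L$.

\subsection{The unweighted estimate}

Both proofs use a bound for tubes of a single length. Let $N_\delta f(x)$ be the supremum of the averages of $|f|$ over the $\delta$-tubes containing $x$.

\begin{theorem}\label{nik}
$\|N_\delta f\|_{L^n(\RR^n)}\le C_n L^2\|f\|_{L^n(\RR^n)}$.
\end{theorem}

This is the Nikodym form of the Kakeya maximal estimate. Up to factors of $\delta^{-\epsilon}$, the two forms are equivalent by \cite{Tao}. The planar case goes back to C\'ordoba \cite{C}, and for $n=3$ a bound $C_\epsilon\delta^{-\epsilon}$ follows from \cite{O}. We need the estimate in every dimension and with a logarithmic loss, so we include a complete proof.

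\subsection{Simple examples}

Take $w=1$, and let $f$ be the characteristic function of $B(0,\delta)$. Then $K_\delta f\ge c\delta$ on the unit ball. So the power of $\delta$ in \eqref{main} cannot be improved.

Next let $f$ and $w$ be the characteristic functions of two $\delta$-tubes along the same line, at distance 1 from each other. The $p$-th power of the left side of \eqref{main} is about $\delta^{n-1}$, and $\int f^pMw$ is about $\delta^{2n-2}$. So for no $p>1$ can we replace $K_\delta w$ by $Mw$.

Finally, the quadric $x_1x_2-x_3x_4=1$ in $\RR^4$ contains a three-parameter family of lines. It gives about $\delta^{-3}$ tubes which obey Wolff's non-clustering axioms, and whose union has volume about $\delta$ (see \cite{GZ}). Because of examples like this one, we need a different argument above dimension three.

\subsection{Main ideas of the proof}

The basic situation is as follows. We have a set $\cQ$ of $\delta$-cubes on which $K_\delta w\le t$. Each point of a set $F$ lies in a $\delta$-tube that meets $k$ of these cubes. We want to bound $w(F)$.

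The hypothesis on $K_\delta w$ says that $w$ has average $O(t)$ on any convex set that contains one of our tubes. If we choose points of $F$ at random according to $w$, then the corresponding tubes do not cluster in convex sets. In $\RR^3$, Theorem \ref{wz} gives a lower bound for the volume of their union and Theorem \ref{nik} gives an upper bound. We compare the two.

In higher dimensions, we apply Theorem \ref{nik} to a neighborhood of $F$. This gives the best power of $k$ but loses a factor, which may be as large as $1/\delta$. Counting pairs of cubes gives a poor power of $k$ but gains a factor, which may be as large as $\delta^{-(n-1)/2}$. The loss and the gain turn out to be powers of the same parameter, which measures how far the $k$ cubes are spread out along the tube. A geometric mean cancels this parameter and produces $p_n$.

The proof of Theorem \ref{nik} is modeled on Dvir's polynomial method \cite{D} and its maximal function version \cite{EOT}. As in Arsovski's $p$-adic argument \cite{Ar}, we enlarge the ambient space, and we propagate smallness along lines in place of exact vanishing. Our larger space is the quaternionic space $\HH^n$. The logarithm of the polynomial is replaced by a function that is subharmonic on every quaternionic line. Two numerical facts make the quaternions suitable. A complex line has real codimension 2 in a quaternionic line, so smallness spreads from its $\delta$-neighborhood with only a logarithmic loss. Also, lowering the function by 1 on a $\delta$-ball costs Monge--Amp\`ere mass about $\delta^{2n}$, which is the volume of a $\delta$-ball in $\mathbb C^n$.

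\subsection{Organization of the paper}

Section \ref{secback} collects what we need about the quaternionic Monge--Amp\`ere operator, and Section \ref{secnik} proves Theorem \ref{nik}. Section \ref{secone} contains the weighted estimates for tubes of length 1. In Section \ref{secall} we pass to tubes of all lengths and finish the proofs of Theorems \ref{three} and \ref{high}.

We write $X\lesssim Y$ if $X\le CY$, where $C$ depends only on $n$, on the exponent $p$, and on any subscripts.

\section{Background on the quaternionic Monge--Amp\`ere operator}\label{secback}

The theory in this section is due to Alesker \cite{A1}, \cite{A2}. We only use smooth functions, and so we can check the required integrations by parts directly.

We regard $\HH^n$ as a space of column vectors with scalars acting on the right. We identify it with $\RR^{4n}$, with inner product $\langle\xi,v\rangle=\operatorname{Re}(\xi^*v)$. Let $S$ be a real symmetric $4n\times4n$ matrix. The quadratic form on the right side of the next formula is invariant under right multiplication by unit quaternions. So there is a unique quaternionic $n\times n$ matrix $H(S)$, with $H(S)^*=H(S)$, such that
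$$v^*H(S)v=\sum_{e\in\{1,i,j,k\}}\langle S(ve),ve\rangle .$$
For the real rank one matrix $S=\xi\xi^T$, the sum is $|\xi^*v|^2$. Hence
\begin{equation}\label{rankone}
H(\xi\xi^T)=\xi\xi^* .
\end{equation}

For a smooth real function $u$ we write $Hu=H(D^2u)$. This is the matrix $(\partial^2u/\partial\bar q_i\partial q_j)$ of \cite{A2}. The number $v^*Hu(q)v$ is the Laplacian at $\tau=0$ of the function $\tau\mapsto u(q+v\tau)$ on $\HH=\RR^4$. We call $u$ plurisubharmonic if $Hu\ge0$ everywhere. Such a function is subharmonic on each quaternionic line, and therefore also on $\RR^{4n}$.

The Moore determinant $\det A$ is a real homogeneous polynomial of degree $n$ on the quaternionic matrices with $A^*=A$. It is the usual determinant on real diagonal matrices, and
\begin{equation}\label{moore}
\det(CAC^*)=\det(CC^*)\det A
\end{equation}
for every quaternionic $n\times n$ matrix $C$. (See Section 1 of \cite{A2}.) By the spectral theorem, $\det A$ is the product of the eigenvalues of $A$, and every $A\ge0$ is a sum of matrices $\xi\xi^*$.

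We will use the following existence theorem, which is Theorem 0.1.4 in the arXiv version of \cite{A2}.

\begin{theorem}[Alesker]\label{alesker}
Let $B\subset\HH^n$ be a ball, and let $g\in C^\infty(\bar B)$ be strictly positive. There is a plurisubharmonic $u\in C^\infty(\bar B)$ with $\det Hu=g$ in $B$ and $u=0$ on $\partial B$.
\end{theorem}

Let $\cD(S_1,\dots,S_n)$ be the symmetric $n$-linear form on real symmetric matrices with $\cD(S,\dots,S)=\det H(S)$. It depends only on the matrices $H(S_i)$.

\begin{lemma}\label{algebra}
If all $H(S_i)\ge0$, then $\cD(S_1,\dots,S_n)\ge0$. Also, for any $\xi$ and any $S_3,\dots,S_n$,
$$\cD(\xi\xi^T,\xi\xi^T,S_3,\dots,S_n)=0 .$$
\end{lemma}

\begin{proof}
Let $C$ be the quaternionic matrix with columns $\xi_1,\dots,\xi_n$. By \eqref{rankone} and \eqref{moore}, for real $t_i$ we have $\det H(\sum t_i\xi_i\xi_i^T)=t_1\cdots t_n\det(CC^*)$. Comparing the coefficients of $t_1\cdots t_n$ gives
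$$\cD(\xi_1\xi_1^T,\dots,\xi_n\xi_n^T)=\det(CC^*)/n!.$$
This is non-negative, and it is zero if $\xi_1=\xi_2$. Both claims now follow by multilinearity.
\end{proof}

In particular, $0\le H(S)\le H(S')$ implies $\det H(S)\le\det H(S')$.

\begin{lemma}\label{divergence}
Let $u_2,\dots,u_n$ be smooth and plurisubharmonic, and define
$$\cL g=\cD(D^2g,D^2u_2,\dots,D^2u_n).$$
Then $\cL g=\operatorname{div}(a\nabla g)$, where $a$ is a smooth field of positive semi-definite real symmetric matrices.
\end{lemma}

\begin{proof}
Write $\xi\odot\zeta=(\xi\zeta^T+\zeta\xi^T)/2$, and let $e_\alpha$ be the standard basis of $\RR^{4n}$. Then $\cL g=\sum a_{\alpha\beta}\partial_\alpha\partial_\beta g$, with $a_{\alpha\beta}=\cD(e_\alpha\odot e_\beta,D^2u_2,\dots,D^2u_n)$. By Lemma \ref{algebra},
$$\langle a\xi,\xi\rangle=\cD(\xi\xi^T,D^2u_2,\dots,D^2u_n)\ge0.$$

It remains to show that $\sum_\alpha\partial_\alpha a_{\alpha\beta}=0$. By the product rule, this expression is the sum over $m=2,\dots,n$ of
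\begin{equation}\label{third}
\sum_{\alpha,\gamma,\kappa}(\partial_\alpha\partial_\gamma\partial_\kappa u_m)\,\cD(e_\alpha\odot e_\beta,\ e_\gamma\odot e_\kappa,\ \dots),
\end{equation}
where the dots stand for the other $n-2$ Hessians at the given point. Differentiate the identity in Lemma \ref{algebra} with respect to $\xi$, in the direction $e_\beta$. We get $\cD(\xi\odot e_\beta,\xi\xi^T,\dots)=0$ for all $\xi$. So the coefficients in \eqref{third} vanish after symmetrizing in $\alpha,\gamma,\kappa$. The third derivatives of $u_m$ are symmetric, and so \eqref{third} is zero.
\end{proof}

The next lemma is the quaternionic version of an inequality of B\l ocki \cite{Bl}, with the same proof.

\begin{lemma}\label{blocki}
Let $u,\psi\in C^\infty(\bar B)$ be plurisubharmonic. Suppose that $u=0$ on $\partial B$ and that $-\Lambda\le\psi\le0$. Then $u\le 0$, and
$$\int_B(-u)^n\det H\psi\le n!\,\Lambda^n\int_B\det Hu .$$
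\end{lemma}

\begin{proof}
The maximum principle gives $u\le0$. Let
$$I_m=\int_B(-u)^m\,\cD(D^2\psi,\dots,D^2\psi,D^2u,\dots,D^2u),$$
with $m$ copies of $\psi$ and $n-m$ copies of $u$. It suffices to show that $I_m\le m\Lambda I_{m-1}$ for $1\le m\le n$.

Form the operator $\cL$ from $m-1$ copies of $\psi$ and $n-m$ copies of $u$, and put $g=(-u)^m$. Since $g=0$ on $\partial B$, Lemma \ref{divergence} and Green's formula give
$$I_m=\int_Bg\,\cL\psi=\int_B\psi\,\cL g-\int_{\partial B}\psi\,\langle a\nabla g,\nu\rangle,$$
where $\nu$ is the outer normal. On $\partial B$, the vector $\nabla g$ is a non-positive multiple of $\nu$. So $\psi\langle a\nabla g,\nu\rangle\ge0$, and $I_m\le\int\psi\,\cL g$. Because $a\ge0$, the chain rule gives $\cL g\ge-m(-u)^{m-1}\cL u$. Also $\cL u\ge0$. Therefore $\psi\,\cL g\le m\Lambda(-u)^{m-1}\cL u$, and we integrate.
\end{proof}

\section{The unweighted estimate}\label{secnik}

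It helps to have the finite field argument of \cite{D} in mind. Suppose that $E\subset\FF_q^n$, and that each point of $\FF_q^n$ lies on a line with at least $q/2$ points in $E$. First we find a non-zero polynomial of degree $\lesssim|E|^{1/n}$ that vanishes on $E$. Second, if the degree is below $q/2$, then the polynomial vanishes on each of the lines. Third, a polynomial of such low degree cannot vanish everywhere. Hence $|E|\gtrsim q^n$.

Our proof has the same three steps. The first comes from Theorem \ref{alesker} and the third from Lemma \ref{blocki}. The second comes from the following fact about $\RR^4$.

\begin{lemma}\label{spread}
Let $m$ be the uniform probability measure on
$$\Sigma=\{t+si+\tau' :\ t,s\in[-1,1],\ \tau'\in\RR j+\RR k,\ |\tau'|\le\delta\}\subset\HH .$$
If $V\ge0$ is smooth and superharmonic on $\{|\tau|<6\}$, then $\int V\,dm\lesssim L\,V(0)$.
\end{lemma}

\begin{proof}
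Write $B_r$ for the ball of radius $r$ about $0$ in $\HH$, so that $\Sigma\subset \bar B_{3/2}$. Let $\Phi(\tau)=c\int|\tau-\sigma|^{-2}dm(\sigma)$ be the Newtonian potential, with $-\Delta\Phi=m$. Any ball of radius $r$ has $m$-measure $\lesssim\min(r^2,r^4\delta^{-2})$. Summing over dyadic $r$, we get $0\le\Phi\lesssim L$. Outside $B_2$, both $\Phi$ and $|\nabla\Phi|$ are $\lesssim1$.

Let $0\le\chi\le1$ be a smooth cutoff, equal to 1 on $B_3$ and supported in $B_4$. Then $-\Delta(\chi\Phi)$ is $m$ plus a function of size $O(1)$ supported in $B_4$. Since $-\Delta V\ge0$,
$$\int V\,dm\le\int\chi\Phi\,(-\Delta V)+C\int_{B_4}V\lesssim L\int_{B_4}(-\Delta V)+\int_{B_4}V .$$
Testing $-\Delta V$ against a cutoff that equals 1 on $B_4$ and is supported in $B_5$, we see that $\int_{B_4}(-\Delta V)\lesssim\int_{B_5}V$. The mean value inequality gives $\int_{B_5}V\lesssim V(0)$.
\end{proof}

\begin{proof}[Proof of Theorem \ref{nik}]
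A $\delta$-tube has diameter at most 2. By covering $\RR^n$ with unit balls, it is enough to prove
$$\int_{|x|\le1}(N_\delta f)^n\lesssim L^{2n}\|f\|_n^n$$
for a non-zero $f\ge0$ in $L^n$ supported in $\{|x|\le3\}$.

Put $f_1(x)=\delta^{-n}\int_{B(x,3\delta)}f$. Let $T$ be a $\delta$-tube containing $x$, with unit direction $v$. Each point of $T$ is within $3\delta$ of $x+tv$ for a set of $t\in[-1,1]$ of measure at least $\delta$. Hence
\begin{equation}\label{lineavg}
N_\delta f(x)\lesssim\sup_{v\in S^{n-1}}\int_{-1}^1f_1(x+tv)\,dt .
\end{equation}
By convolving $f$ with a bump at scale $\delta$, we get a smooth $\phi\ge0$ with $\|\phi\|_n\lesssim\|f\|_n$, such that $\phi(x')\ge f_1(x)$ whenever $|x-x'|\le\delta$.

We write a point of $\HH^n$ as $q=x+yi+z$, where $x,y\in\RR^n$ and $z\in(\RR j+\RR k)^n\cong\RR^{2n}$. Let $B\subset\HH^n$ be the ball of radius 10 about the origin.

\smallskip
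Step 1. We construct a function that is very negative where $f$ is large. Let $0\le\chi(z)\le1$ be smooth, equal to 1 for $|z|\le3\delta$ and to 0 for $|z|\ge4\delta$. By Theorem \ref{alesker}, there is a plurisubharmonic $u\le0$, vanishing on $\partial B$, with
$$\det Hu=\delta^{-2n}\phi(x)^n\chi(z)+\|f\|_n^n .$$
Since $z$ has $2n$ real coordinates,
\begin{equation}\label{mass}
\int_B\det Hu\lesssim\|f\|_n^n .
\end{equation}
We claim that
\begin{equation}\label{dip}
u(q)\le-f_1(x)/8\qquad\text{if }|q|\le9\text{ and }|z|\le2\delta .
\end{equation}
Take $0\le c<f_1(x)/8$. On the ball $|q'-q|\le\delta$, consider $b(q')=c\,(\delta^{-2}|q'-q|^2-1)$. We have $Hb=8c\,\delta^{-2}I$, so $\det Hb<\det Hu$ on this ball. At an interior maximum of $u-b$ we would have $0\le Hu\le Hb$, which is impossible. On the boundary of the ball, $u\le0=b$. Thus $u(q)\le b(q)=-c$, which proves \eqref{dip}.

\smallskip
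Step 2. We spread this information along lines. Suppose that $|x|,|y|\le1$ and $|z|\le\delta$, and let $v\in\RR^n$ be a unit vector. The function $V(\tau)=-u(q+v\tau)$ is non-negative and superharmonic for $|\tau|<6$. If $\tau=t+si+\tau'\in\Sigma$, then the three components of $q+v\tau$ are $x+tv$, $y+sv$ and $z+v\tau'$. By \eqref{dip}, $V(\tau)\ge f_1(x+tv)/8$. Lemma \ref{spread} and \eqref{lineavg} now give
\begin{equation}\label{major}
N_\delta f(x)\lesssim L\,(-u(q))\qquad\text{if }|x|,|y|\le1\text{ and }|z|\le\delta .
\end{equation}

\smallskip
Step 3. We show that $-u$ cannot be large on much of this region. Let $h=|z|^2+\delta^2$ and $\psi=\log(h/101)$. Then $-CL\le\psi\le0$ on $\bar B$.

For a quaternion $a$, the vectors $a,ai,aj,ak$ are orthogonal and have length $|a|$. So the squared lengths of their projections to $\RR j+\RR k$ add up to $2|a|^2$. It follows that $Hh=4I$. The gradient of $h$ is $2z$, and \eqref{rankone} gives
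$$H\psi=\frac{4I}{h}-\frac{4zz^*}{h^2}\ge\frac{4\delta^2}{h^2}\,I .$$
Hence $\psi$ is plurisubharmonic, and $\det H\psi\ge\delta^{-2n}$ where $|z|\le\delta$. By \eqref{major}, Lemma \ref{blocki} and \eqref{mass},
$$\int_{|x|\le1}(N_\delta f)^n\lesssim L^n\delta^{-2n}\int_{B\cap\{|z|\le\delta\}}(-u)^n\le L^n\int_B(-u)^n\det H\psi\lesssim L^{2n}\|f\|_n^n .\qedhere$$
\end{proof}

We will apply the theorem in the following form. By a set of $\delta$-cubes, we mean a finite set of cubes from a grid of side length $\delta$.

\begin{cor}\label{rich}
Let $\cQ$ be a set of $\delta$-cubes, let $A\ge1$, and let $k>0$. Suppose that each point $x$ of a measurable set $G$ lies on a line $l$ with this property: at least $k$ cubes of $\cQ$ have their centers within $A\delta$ of $l$ and within $A$ of $x$. Then
$$|G|\lesssim_AL^{2n}k^{-n}\,\#\cQ .$$
\end{cor}

\begin{proof}
Let $E$ be the union of the cubes, and let $A'=C_nA$ with $C_n$ large. Each $x\in G$ lies in a tube of length $A'$ and radius $A'\delta$ that contains at least $k$ cubes. The density of $E$ in this tube is $\gtrsim_Ak\delta$. Dilate by $1/A'$, and apply Theorem \ref{nik} and Chebyshev's inequality, noting that $|E|=\delta^n\#\cQ$.
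\end{proof}

\section{Weighted estimates at one scale}\label{secone}

\subsection{Convex sets}

The value of $K_\delta w$ at one point controls the average of $w$ on all convex sets through that point which are not too thin.

\begin{lemma}\label{convex}
Let $W\subset\RR^n$ be a convex set of diameter $D$ that contains a ball of radius $\delta D/A$. Then for every $y\in W$,
$$w(W)\lesssim_A|W|\,K_\delta w(y).$$
\end{lemma}

\begin{proof}
Cover the unit sphere by boundedly overlapping caps $\theta$, with centers $e_\theta$ and Euclidean radius $\delta/2$. Let $\rho_\theta$ be the supremum of the $s\ge0$ such that $y+se\in W$ for some $e\in\theta$. The sectors
$$C_\theta=\{y+se:\ e\in\theta,\ 0<s\le\rho_\theta\}$$
cover $W\setminus\{y\}$. A non-empty sector lies in the tube with axis $[y,y+\rho_\theta e_\theta]$ and radius $\delta\rho_\theta$. This tube contains $y$ and has volume $\lesssim|C_\theta|$. So $w(W)\lesssim K_\delta w(y)\sum|C_\theta|$.

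By convexity, each sector lies in the closed $\delta D$-neighborhood of $W$. This neighborhood is contained in a dilate of $\bar W$ by the factor $1+A$. The sectors have bounded overlap, so $\sum|C_\theta|\lesssim_A|W|$.
\end{proof}

Two special cases will be useful. We have $Mw\lesssim K_\delta w$, and $K_\delta$ changes by a bounded factor if we change $\delta$ by a bounded factor. From now on we assume that $\delta$ is a power of 2.

The rest of this section concerns the following situation.

\begin{hypoth}\label{hyp}
Let $t>0$, and let $k$ be a positive integer. Let $w$ be a weight, $\cQ$ a set of $\delta$-cubes, and $F$ a non-empty measurable subset of a unit cube. Suppose that:
\begin{enumerate}
\item each cube of $\cQ$ contains a point where $K_\delta w\le t$;
\item each $x\in F$ lies in a $\delta$-tube $T_x$ that meets at least $k$ cubes of $\cQ$.
\end{enumerate}
\end{hypoth}

Tubes are open, so countably many of the $T_x$ cover $F$. We may therefore assume that $x\mapsto T_x$ is measurable and takes countably many values.

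Suppose that $W$ is a convex set of diameter $\lesssim1$, which contains a ball of radius $\delta$ and meets a cube of $\cQ$. Its closed $\sqrt n\,\delta$-neighborhood has volume $\lesssim|W|$ and contains a point where $K_\delta w\le t$. So Lemma \ref{convex} gives
\begin{equation}\label{light}
w(W)\lesssim t\,|W| .
\end{equation}
In particular, $w(F)\lesssim t$.

\subsection{Three dimensions}

\begin{prop}\label{onethree}
Assume Hypotheses \ref{hyp} with $n=3$. For every $\epsilon>0$,
$$w(F)\lesssim_\epsilon\delta^{-\epsilon}\,t\,k^{-3}\,\#\cQ .$$
\end{prop}

\begin{proof}
Let $U=\bigcup_{x\in F}T_x$. By Corollary \ref{rich}, $|U|\lesssim L^6k^{-3}\#\cQ$. So it is enough to show that for every $\beta>0$,
\begin{equation}\label{lower}
|U|\gtrsim_\beta L^{-1}\delta^\beta\,w(F)/t .
\end{equation}
Let $J$ be the integer part of $w(F)/(t\delta^2)$. We know that $|U|\ge\delta^2$ and $w(F)\lesssim t$. So we can assume that $J\ge1$, and that $\delta$ is small in terms of $\beta$.

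Choose $x_1,\dots,x_J\in F$ independently, with probability density $w/w(F)$. We will check that the tubes $T_{x_i}$ do not cluster.

By John's theorem and rounding, there is a family of at most $\delta^{-C}$ boxes of diameter $\lesssim1$ with the following property. If $W$ is the convex hull of some of the tubes $T_x$, then $W$ lies in a box of the family with volume $\lesssim|W|$. We discard the boxes that contain no tube $T_x$. Let $W'$ be one of the remaining boxes. If $T_{x_i}\subset W'$, then $x_i\in W'$. By \eqref{light}, the expected number of such $i$ is at most
$$J\,w(W')/w(F)\lesssim\delta^{-2}|W'| .$$
Also $\delta^{-2}|W'|\ge1$. For a large constant $C_1$, Chernoff's inequality shows that the number of such $i$ exceeds $C_1L\delta^{-2}|W'|$ with probability at most $2^{-C_1L}\le\delta^{C_1}$. Taking a union bound over the boxes, we can fix $x_1,\dots,x_J$ so that
$$\#\{i:\ T_{x_i}\subset W\}\lesssim L\,\delta^{-2}|W|\qquad\text{for every convex }W .$$

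In particular, each tube is repeated $\lesssim L$ times. The set $\TT$ of distinct tubes $T_{x_i}$ has $\gtrsim J/L$ elements, and it obeys the hypothesis of Theorem \ref{wz}. That theorem gives $|U|\gtrsim\delta^\beta\delta^2J/L$, which is \eqref{lower}.
\end{proof}

\subsection{All dimensions}

\begin{prop}\label{onehigh}
Assume Hypotheses \ref{hyp}. Then
$$w(F)\lesssim L^{3n+2}\,t\,k^{-p_n}\,\#\cQ .$$
\end{prop}

\begin{proof}
We first find the scale at which the cubes are spread along each tube, in the spirit of Wolff's two-ends reduction \cite{W}. Then we prove two estimates in terms of this scale, and we combine them.

\smallskip
Step 1. For each tube $T_x$, choose exactly $k$ cubes of $\cQ$ that meet it, and let $Y_x$ be the set of their centers. The scale of an ordered pair $(a,b)\in Y_x\times Y_x$ is the least $r\in\{\delta,2\delta,4\delta,\dots\}$ with $|a-b|\le r$. There are $O(L)$ possible scales. So some $r=r_x\lesssim 1$ is the scale of $\gtrsim k^2/L$ pairs.

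Tile $\RR^n$ by dyadic cubes $P$ of side $r$, and let $3P$ be the closed concentric cube of side $3r$. Let $k_P=\#(Y_x\cap3P)$, and let $\pi_P$ be the number of pairs $(a,b)$ of scale $r$ with $a\in P$. Then $\pi_P\le k_P^2$ and $\sum k_P\lesssim k$. Therefore
$$k^2/L\lesssim\sum_P\pi_P\lesssim k\max_P\pi_P^{1/2}.$$
We get a cube $P_x$ such that $Y_x\cap3P_x$ contains $\gtrsim(k/L)^2$ pairs of scale $r$, and hence $\gtrsim k/L$ points. Fix one of these points, $a_x$. All of these choices can be made to depend only on $T_x$. Let $\rho_x$ be the least power of 2 with $\rho_x\ge r_x+|x-a_x|$.

The pair $(r_x,\rho_x)$ takes $O(L^2)$ values. At the cost of a factor $L^2$, we assume that it equals $(r,\rho)$ for all $x\in F$. We set
$$R=r/\delta\ge1 .$$

\smallskip
Step 2. We count pairs, as in the classical arguments for the exponent $(n+1)/2$ (see \cite{CDR}, \cite{Bo}). Fix $P$. Let $F_P=\{x\in F:P_x=P\}$, and let $m_P$ be the number of centers of cubes of $\cQ$ in $3P$.

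Consider a pair of centers $(a,b)$ of scale $r$. If $a,b\in Y_x$, then both points are within $O(\delta)$ of the axis of $T_x$. When $R>1$ we have $|a-b|>r/2$, so all such $x$ lie in one tube of length $O(1)$ and radius $O(1/R)$ through $a$ and $b$. When $R=1$ the same statement is trivial. By \eqref{light}, the set of such $x$ has $w$-measure $\lesssim tR^{1-n}$. Summing over the pairs in $3P$,
$$w(F_P)\,(k/L)^2\lesssim m_P^2\,t\,R^{1-n}.$$
Multiply this by the inequality $w(F_P)\lesssim t$, take the square root, and sum over $P$. We obtain
\begin{equation}\label{first}
w(F)\lesssim L\,t\,R^{-(n-1)/2}\,k^{-1}\,\#\cQ .
\end{equation}

\smallskip
Step 3. We thicken $F$ and use the unweighted estimate. Let $s=\rho/R$, so that $\delta\le s\le\rho$. We claim that for $x\in F$ and $x'\in B(x,s)$, some line through $x'$ passes within $O(\delta)$ of every point of $Y_x\cap3P_x$.

Let $C_2$ be a large constant. If $\rho\le C_2r$, then $s\le C_2\delta$, and we take the line parallel to $T_x$. If $R\le C_2$, then $3P_x$ has diameter $O(\delta)$, and we take a line through $x'$ and $a_x$. In the remaining case $|x'-a_x|\gtrsim\rho$, and both $x'$ and $a_x$ are within $O(s)$ of the axis of $T_x$. So the line through $x'$ and $a_x$ makes an angle $\lesssim s/\rho=\delta/r$ with the axis. Each point of $Y_x\cap3P_x$ is within $O(\delta)$ of the axis and within $O(r)$ of $a_x$. It is therefore within $O(\delta)$ of this line. This proves the claim.

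Let $G$ be the open $s$-neighborhood of $F$. By the claim, we can apply Corollary \ref{rich} to $G$, with $ck/L$ in place of $k$:
$$|G|\lesssim L^{3n}k^{-n}\,\#\cQ .$$
For $x\in F$, apply \eqref{light} to the $s$-neighborhood of the segment $[x,a_x]$. This gives
$$w(B(x,s))\lesssim t\,s^{n-1}\rho=t\,R\,s^n .$$
A maximal $s$-separated subset of $F$ has $\lesssim s^{-n}|G|$ points, and the $s$-balls about these points cover $F$. Hence
\begin{equation}\label{second}
w(F)\lesssim L^{3n}\,t\,R\,k^{-n}\,\#\cQ .
\end{equation}

\smallskip
Step 4. Raise \eqref{first} to the power $\frac2{n+1}$ and \eqref{second} to the power $\frac{n-1}{n+1}$, and multiply. The powers of $R$ cancel. The exponent of $k$ is $-\frac{2+n(n-1)}{n+1}=-p_n$.
\end{proof}

\section{Tubes of all lengths}\label{secall}

Theorems \ref{three} and \ref{high} follow at once from Propositions \ref{onethree} and \ref{onehigh} together with the next proposition, applied with $p_0=3$ and with $p_0=p_n$.

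\begin{prop}\label{transfer}
Let $4/3\le p_0\le n$ and $A\ge1$, and fix $\delta$. Suppose that
\begin{equation}\label{assume}
w(F)\le A\,t\,k^{-p_0}\,\#\cQ
\end{equation}
whenever Hypotheses \ref{hyp} hold. Then for $1<p\le p_0$ and every weight $w$,
$$\|K_\delta f\|_{L^p(w)}\lesssim A\,L^{C_n}\,\delta^{1-n/p}\,\|f\|_{L^p(K_\delta w)} .$$
\end{prop}

There are infinitely many lengths to consider. The point of the proof is that, once we remove the set where $Mf$ is large, each part of $f$ matters for only $O(L)$ of them.

Let $M$ be the uncentered maximal operator over axis-parallel cubes, and write $\omega=K_\delta w$. We have $Mw\lesssim\omega\lesssim\delta^{1-n}Mw$, and $Mw$ is either finite almost everywhere or infinite everywhere. So, apart from trivial cases, $0<\omega<\infty$ almost everywhere.

\subsection{The weak type estimate}

\begin{lemma}\label{weak}
Assume \eqref{assume}, and put $p=p_0$. Then for all $\lambda>0$,
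$$\lambda^p\,w(\{K_\delta f>\lambda\})\lesssim A\,L^{2p+1}\,\delta^{p-n}\int|f|^p\omega .$$
\end{lemma}

\begin{proof}
By monotone convergence we may take $f\ge0$ bounded and compactly supported. Changing $K_\delta f$ by a bounded factor, we may use only tubes whose length is a power of 2. We normalize $\lambda=1$.

Let $c_1>0$ be a small dimensional constant, and let $\Omega=\{Mf>7^{-n}c_1\}$. By \eqref{fs},
$$w(\Omega)\lesssim\int f^pMw\lesssim\int f^p\omega .$$
So we only have to consider points outside $\Omega$.

Let $P$ be a dyadic cube of side $\ell$. Let $F_P$ be the set of $x\in P\setminus\Omega$ that lie in a tube of length $\ell$ and radius $\delta\ell$ on which the average of $f$ exceeds 1. We call $P$ active if $F_P$ is non-empty. The cells of $P$ are the dyadic cubes of side $\delta\ell$ that tile $5P$. For a cell $Q$, let $f_Q$ be the average of $f$ on $Q$, and let $t_Q=\inf_Q\omega$. Let $\cH_P$ be the set of cells with $f_Q>c_1$. We claim that for every active $P$,
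\begin{equation}\label{local}
w(F_P)\lesssim A\,L^{2p}\,\delta^{p-n}\sum_{Q\in\cH_P}|Q|\,t_Q\,f_Q^p .
\end{equation}

Let $x\in F_P$, and let $T\subset 5P$ be its tube. This tube meets $\lesssim1/\delta$ cells, and the sum of $f_Q$ over these cells is $\gtrsim1/\delta$. If $c_1$ is small enough, it follows that
\begin{equation}\label{heavy}
\sum_{Q\in\cH_P,\ Q\cap T\ne\emptyset}f_Q\gtrsim1/\delta .
\end{equation}
Since $x\notin\Omega$, every cell has $f_Q\lesssim\delta^{-n}$.

Let $t_0$ be the average of $w$ on $5P$, which we may assume to be positive. By Lemma \ref{convex}, every cell has $t_Q\gtrsim t_0$. If some $Q\in\cH_P$ has $t_Q\ge\delta^{-n}t_0$, then $w(F_P)\lesssim t_0\ell^n\le|Q|\,t_Q$, and \eqref{local} holds. Otherwise $\cH_P$ splits into $O(L^2)$ classes
$$\cQ_{h,t}=\{Q\in\cH_P:\ h/2<f_Q\le h,\ t/2\le t_Q<t\},$$
where $h$ and $t$ are powers of 2. By \eqref{heavy}, for each $x\in F_P$ there is a class in which the tube of $x$ meets at least $k_h=\lceil c/(\delta hL^2)\rceil$ cells. Let $F_{h,t}$ be the set of points of $F_P$ that lie in a tube of length $\ell$ and radius $\delta\ell$ meeting at least $k_h$ cells of $\cQ_{h,t}$. These sets cover $F_P$. The operator $K_\delta$ commutes with dilations, so we can dilate by $1/\ell$ and apply \eqref{assume}:
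$$w(F_{h,t})\le A\,t\,\ell^n\,k_h^{-p}\,\#\cQ_{h,t}\lesssim A\,L^{2p}\,\delta^{p-n}\sum_{Q\in\cQ_{h,t}}|Q|\,t_Q\,f_Q^p .$$
Summing over the classes proves \eqref{local}.

By Jensen's inequality, $|Q|\,t_Qf_Q^p\le\int_Qf^p\omega$. To finish, we show that any point $y$ lies in $Q$ for only $O(L)$ pairs $(P,Q)$ with $P$ active and $Q\in\cH_P$. For each side length of $P$ there are $O(1)$ such pairs. Suppose that $(P,Q)$ and $(P',Q')$ are two of them, and that the side lengths $\ell,\ell'$ of $P,P'$ obey $\ell\le\delta\ell'$. Pick $x\in F_P$. Since $y\in5P\cap Q'$ and $Q'$ has side at least $\ell$, the point $x$ lies in $7Q'$. Then
$$c_1<f_{Q'}\le7^nMf(x)\le c_1,$$
which is a contradiction. So any two side lengths that occur differ by a factor less than $1/\delta$, and there are $O(L)$ of them.
\end{proof}

\subsection{The end of the proof}

\begin{proof}[Proof of Proposition \ref{transfer}]
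We view $K_\delta$ as an operator from functions on $(\RR^n,\omega\,dx)$ to functions on $(\RR^n,w\,dx)$. We have three bounds for it.

\begin{itemize}
\item It has weak type $(1,1)$ with norm $\lesssim\delta^{1-n}$. This follows from \eqref{fs}, because $K_\delta f\lesssim\delta^{1-n}Mf$ and $Mw\lesssim\omega$.
\item It has weak type $(p_0,p_0)$ with norm $\lesssim AL^3\delta^{1-n/p_0}$, by Lemma \ref{weak}.
\item It is bounded on $L^\infty$ with norm 1.
\end{itemize}

The exponent $1-n/p$ is an affine function of $1/p$. So for $1<p<p_0$, the Marcinkiewicz theorem gives the strong type bound
$$C\Big(\frac1{p-1}+\frac1{p_0-p}\Big)A\,L^3\,\delta^{1-n/p}.$$
For $p_0<p\le p_0+1$, it gives the bound $C(p-p_0)^{-1}AL^3\delta^{1-n/p_0}$. At the two exponents $p_0\pm\frac1{10L}$, these bounds are both $\lesssim AL^4\delta^{1-n/p_0}$. We interpolate once more between these two exponents, which costs at most another factor $L$. This gives the estimate at $p=p_0$.
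\end{proof}

This completes the proofs of Theorems \ref{three} and \ref{high}.

\end{document}
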